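\documentclass[11pt]{article}
\usepackage[vmargin={3cm,3.5cm},hmargin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{The Ising magnetization on $\Z^2$ has a natural boundary\\ at almost every temperature below $T_c$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for the Ising model on $\Z^2$, at every $\beta>\beta_c$ outside a set of capacity zero, the holomorphic function
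\[
h\longmapsto\langle\sigma_0\rangle_{\beta,h},\qquad \re h>0,
\]
cannot be continued across any point of the imaginary axis. The Lee--Yang circle is thus a natural boundary, also at temperatures arbitrarily close to the critical one, and Langer's continuation to a metastable branch does not exist on the lattice. The proof rests on an FK representation that is valid in an imaginary field and in which the clusters have exactly their zero-field law. It shows that the Lee--Yang zeros move analytically with the temperature in the whole ordered phase, which transfers the question to zero temperature.
\end{abstract}

\section{Introduction}

Let $\T=(\Z/L\Z)^2$. For $\beta>0$ and $h\in\C$, set $u=e^{-2\beta}$ and $z=e^{-2h}$. Up to a positive factor, the partition function of the Ising model on $\T$ is
\[
Z_\T(u,h):=\sum_{\sigma\in\{-1,1\}^\T}u^{D(\sigma)}\exp\Big(h\sum_{x\in\T}\sigma_x\Big),
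\]
where $D(\sigma)$ counts the edges whose two spins disagree. By the Lee--Yang theorem \cite{LY}, its zeros have the form $h=i\theta/2$ with $\theta$ real. As $L\to\infty$, the empirical distribution of the angles $\theta\in\R/2\pi\Z$ converges to a symmetric probability measure $\nu_\beta$. The infinite volume magnetization extends from $h>0$ to the holomorphic function
\begin{equation}\label{e.herglotz}
m(\beta,h)=\langle\sigma_0\rangle_{\beta,h}=\int\frac{e^{i\theta}+z}{e^{i\theta}-z}\,\nu_\beta(d\theta),\qquad \re h>0 .
\end{equation}
The spontaneous magnetization $m^*(\beta)=m(\beta,0+)$ is positive exactly when $\beta>\beta_c=\frac12\ln(1+\sqrt2)$. We write $u_c=e^{-2\beta_c}$.

This paper asks whether \eqref{e.herglotz} can be continued beyond the half-plane. Our main theorem is the following.\footnote{A smooth function $g$ is of Gevrey class $s$ on an interval if $|g^{(j)}|\le B^{j+1}(j!)^s$ there, for some $B$ and all $j$. The case $s=1$ is real analyticity. A set of logarithmic capacity zero has Hausdorff dimension zero, and in particular Lebesgue measure zero.}

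\begin{theorem}\label{th.main}
There is a set $\mathcal E$ of logarithmic capacity zero such that, for every $\beta\in(\beta_c,\infty)\setminus\mathcal E$,
\begin{itemize}
\item[(i)] the function $h\mapsto m(\beta,h)$ has no analytic continuation across any point of the imaginary axis;
\item[(ii)] more strongly, there is no interval on which $\nu_\beta$ has a density of Gevrey class $s<2$.
\end{itemize}
\end{theorem}

The free energy is a primitive of $m$, so (i) holds for it too. The proof combines Asano's form of the Lee--Yang theorem with standard estimates on supercritical planar FK percolation. We do not know whether $\mathcal E$ can be taken empty. Section~\ref{s.without} gives a weaker statement that holds for every $\beta\ge\beta_c$.

\bigskip

We now describe what was known. The singularity of $m$ at $h=0$ has been identified at the two ends of the range $\beta\ge\beta_c$.

\begin{theorem}[Camia, Garban and Newman \cite{CGN}]\label{th.CGN}
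As $h\searrow0$, one has $m(\beta_c,h)\asymp h^{1/15}$.
\end{theorem}

\begin{theorem}[Isakov \cite{Isakov}, see also \cite{FP}]
If $\beta$ is large enough, then $m(\beta,\cdot)$ has right derivatives of all orders at $h=0$, but no analytic continuation through that point.
\end{theorem}

Neither theorem says whether one can go \emph{around} the origin. The droplet theories of Fisher \cite{Fisher} and Langer \cite{Langer} suggest that one can. In Langer's picture, the free energy continues through the Lee--Yang circle up to a cut along the negative $h$ axis, and the jump across the cut describes the decay of the metastable phase. Continuation through the circle is part of the ``standard analyticity'' assumption in the study of the near-critical model by Fonseca and Zamolodchikov \cite{FZ}. Assis, Jacobsen, Jensen, Maillard and McCoy \cite{AJJMM} describe this assumption as universally made for the lattice model and entirely unproved. They discuss its tension with the natural boundary expected for the susceptibility in the temperature variable \cite{ONGP}.

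On the rigorous side, Pirogov--Sinai theory locates the zeros with great precision at very low temperature \cite{BBCKK}. Analyticity in $\beta$ at $h=0$ is known in the whole ordered phase \cite{Ott,DG}. Luo and Tian \cite{LT1,LT2} have used the growth of droplets to exclude Onsager-type formulas and algebraic differential equations for the model in a field. Their results concern the equations that the free energy can satisfy, while ours concerns its domain of holomorphy.

Theorem~\ref{th.main} shows that continuation through the circle fails on the lattice at almost every temperature below $T_c$. This includes the near-critical regime, where the assumption is used. It does not contradict the corresponding conjecture for the scaling limit, because the obstruction is a lattice effect.

Here is the heuristic reason. A square droplet of side $l$ has weight $u^{4l}z^{l^2}$, and $\sum_l u^{4l}z^{l^2}$ is a gap series with the unit circle as natural boundary. At positive temperature the gaps are filled by droplets of other shapes, and the difficulty is to rule out cancellations. We do so by following the zeros down to $u=0$, where squares can be told apart from all other shapes.

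To state the result that makes this possible, let $N_u(\theta):=2\pi\nu_\beta([0,\theta])$, extended to $\R$ by $N_u(\theta+2\pi)=N_u(\theta)+2\pi$.

\begin{theorem}\label{th.motion}
\begin{itemize}
\item[(i)] For every $\beta>\beta_c$, the function $N_u$ is Lipschitz, and $m^*(\beta)\le N_u'\le1/m^*(\beta)$ almost everywhere. Let $\Theta(u,\cdot)$ be its inverse.
\item[(ii)] For every $u_1\in(0,u_c)$ there is $r>0$ such that, for each $\alpha\in\R$, the function $u\mapsto\Theta(u,\alpha)-\alpha$ extends holomorphically from $(0,u_1)$ to the complex $r$-neighborhood of $[0,u_1]$. These extensions are bounded uniformly in $\alpha$.
\end{itemize}
\end{theorem}

One may think of $\Theta(u,\alpha)$ as the position of the zero with label $\alpha$. The zeros thus move analytically with the temperature, although they are nowhere analytically spaced. A foliation by curves of this kind was constructed for the diamond hierarchical lattice in \cite{BLR}.

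The main obstacle to Theorem~\ref{th.motion} is that, away from very low temperature, there is neither a small parameter nor a probability measure. We recover a probability measure in Section~\ref{s.FK}, where the Edwards--Sokal coupling \cite{ES} is extended to complex fields. One consequence is that imaginary fields can only increase the effective coupling between two spins. This is a counterpart of the inequality of Ding, Song and Sun \cite{DSS} for real fields. Section~\ref{s.two} uses the representation to show that there are only two phases at each point of the circle. Section~\ref{s.motion} then treats a complex change of temperature by a simple polymer renormalization of the kind introduced in \cite{BY}. The passage from Theorem~\ref{th.motion} to Theorem~\ref{th.main} follows the classical ideas of Hartogs and Siciak on separate analyticity \cite{Siciak}.

\medskip

We close the introduction with the form of the Lee--Yang theorem that we need. For a finite set $V$ and functions $T,F:\{-1,1\}^V\to\C$, put
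\[
\widehat T(\mathbf z):=\sum_\sigma T(\sigma)\prod_{v:\,\sigma_v=-1}z_v,\qquad [F]_T:=\sum_\sigma F(\sigma)T(\sigma).
\]
We call $T$ {\bf stable} if $\widehat T$ has no zero in the open unit polydisc, and {\bf strictly stable} if it has none in the closed one. Let $\I_P^\pm$ be the indicator that all spins of $P$ equal $\pm1$. For $e=xy$, let $E^e_s$ equal $1$ if $\sigma_x=\sigma_y$ and $s$ otherwise. The following functions are stable: $E_s^e$ for $s\in[-1,1]$, the pins $\I^+_x$, the phases $e^{i\gamma\sigma_x}$ for real $\gamma$, and the fields $\I_x^++\zeta\I_x^-$ for $|\zeta|\le1$.

\begin{theorem}[Asano \cite{Asano}, see also Ruelle \cite{Ruelle}]\label{th.Asano}
A pointwise product of stable functions is stable.
\end{theorem}

For a finite multigraph $G$ with edge parameters $u_e\in[0,1]$, we write $W_G:=\prod_eE^e_{u_e}$.

\begin{corollary}\label{c.LY}
\begin{itemize}
\item[(a)] The product $T$ of a stable and a strictly stable function is strictly stable. In particular $[1]_T\neq0$.
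\item[(b)] If $T$ is stable, then $|[\I_x^-]_T|\le|[\I_x^+]_T|$.
\item[(c)] Let $w$ be the product of $W_G$ with phases and fields, and let $\mathcal T$ be a spanning tree of $G$. Then $|[\I_x^+]_w|\ge\prod_{e\in\mathcal T}(1-u_e)$. In particular, $w\I_x^+$ is strictly stable if $G$ is connected by edges with $u_e<1$.
\end{itemize}
\end{corollary}

\begin{proof}
A function is strictly stable if and only if it remains stable after multiplication by $\tau^{\#\{v:\sigma_v=-1\}}$ for some $\tau>1$. This gives (a). For (b), set $z_v=\tau<1$ for $v\ne x$, note that $\widehat T$ has no zero with $|z_x|<1$, and let $\tau\uparrow1$.

For (c), let $e\in\mathcal T$ join a set $P$ to a vertex $v\notin P$. Apply (b) to $w\I_P^+$ with the factor of $e$ removed. This gives $|[\I_P^+\I_v^-]_w|\le u_e|[\I_{P\cup v}^+]_w|$, so that $|[\I_P^+]_w|\ge(1-u_e)|[\I^+_{P\cup v}]_w|$. Grow $P$ from $\{x\}$ to the whole vertex set, where $|[\I_P^+]_w|=1$.
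\end{proof}

\section{Proof of the natural boundary}

In this section we assume Theorem~\ref{th.motion}. By Vitali's theorem, the extensions in part (ii) are continuous in $\alpha$. Since $m^*(\beta)\to1$ as $u\to0$, part (i) shows that $\Theta(0,\alpha)=\alpha$. Near $u=0$ we can therefore write
\begin{equation}\label{e.Q}
\Theta(u,\alpha)=\alpha+\sum_{k\ge1}Q_k(\alpha)u^k,\qquad \sup|Q_k|\le C^k,
\end{equation}
where the $Q_k$ are real, continuous and $2\pi$-periodic. We use two lemmas.

\begin{lemma}\label{l.degree}
Each $Q_k$ is a trigonometric polynomial of degree at most $k^2/16$. If $k=4l$, the coefficient of $e^{il^2\alpha}$ in $Q_k$ has modulus one.
\end{lemma}

\begin{lemma}\label{l.polar}
Let $1<s<2$ and $B\ge1$. Let $J$ be an open interval of length less than $2\pi$, and let $I\subset(0,u_c)$ be a compact interval. Let $E$ be the set of $u\in I$ for which $\Theta(u,\cdot)$ is smooth on $J$ and satisfies $|\p_\alpha^j\Theta(u,\cdot)|\le B^j(j!)^s$ there for all $j\ge1$. Then $E$ is compact and has capacity zero.
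\end{lemma}

We first deduce Theorem~\ref{th.main}. Let $\mathcal E$ consist of those $\beta$ for which $u$ lies in one of the sets $E$, with $s$, $B$ and the endpoints of $I$ and $J$ rational. A countable union of compact sets of capacity zero has capacity zero, and this property is preserved by the change of variable $u\mapsto\beta$.

Suppose that $\nu_\beta$ has a density of Gevrey class $s<2$ on an interval. We may increase $s$ to a rational number in $(1,2)$. As $N_u'\ge m^*>0$, the inverse function theorem in Gevrey classes \cite{Komatsu} shows that $\Theta(u,\cdot)$ is of class $s$ on some interval. Hence $\beta\in\mathcal E$, which proves (ii).

By \eqref{e.herglotz}, $\re m$ is the Poisson integral of $\nu_\beta$. If $m$ continues across $i\theta_0/2$, then near $\theta_0$ the measure $\nu_\beta$ has the real analytic density $\frac1{2\pi}\re m(\beta,i\theta/2)$. So (ii) implies (i). \qed

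\begin{proof}[Proof of Lemma \ref{l.degree}]
Identify a configuration with its set $S$ of minus spins, and let $\p_eS$ be the edge boundary of $S$. Expand
\[
\frac1{|\T|}\log\sum_{S\subset\T}u^{|\p_e S|}z^{|S|}=\sum_{n\ge1}a_n^\T(u)z^n .
\]
The $a_n^\T$ are polynomials of degree at most $4n$. Differentiating in $h$ and comparing with \eqref{e.herglotz}, we see that they converge to polynomials $a_n$ with
\begin{equation}\label{e.moments}
-n\,a_n(u)=\int e^{-in\theta}\nu_\beta(d\theta)=\frac1{2\pi}\int_0^{2\pi}e^{-in\Theta(u,\alpha)}d\alpha .
\end{equation}

If $|S|<L$, every row and every column that meets $S$ contains at least two edges of $\p_e S$. Hence $|S|\le|\p_e S|^2/16$, with equality only for squares. A monomial $u^kz^n$ of the logarithm comes from nonempty sets $S_1,\dots,S_j$ with $\sum|\p_e S_i|=k$ and $\sum|S_i|=n$. Therefore $n\le k^2/16$, and equality forces $j=1$ and $S_1$ to be a square. The coefficient $a_{n,k}$ of $u^k$ in $a_n$ thus vanishes for $n>k^2/16$, and $a_{l^2,4l}=1$.

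We now argue by induction on $k$. Insert \eqref{e.Q} in \eqref{e.moments} and compare the coefficients of $u^k$. The right side gives $-in\widehat Q_k(n)$, plus the $n$-th Fourier coefficient of a linear combination of products $Q_{k_1}\cdots Q_{k_j}$ with $j\ge2$ and $\sum k_i=k$. These products have degree at most $\sum k_i^2/16<k^2/16$. So $i\widehat Q_k(n)=a_{n,k}$ for all $n\ge k^2/16$. Since $Q_k$ is real, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.polar}]
Compactness follows from the continuity of $\Theta$ in $u$ and the Arzel\`a--Ascoli theorem. Suppose that $E$ has positive capacity. Choose $u_1\in(\max I,u_c)$, and let $U$ be the neighborhood of $[0,u_1]$ given by Theorem~\ref{th.motion}. Let $\chi$ be a function of Gevrey class $s$, compactly supported in $J$ and equal to $1$ on a subinterval $J'$. The functions
\[
b_n(u):=\frac1{2\pi}\int_J\chi(\alpha)\big(\Theta(u,\alpha)-\alpha\big)e^{-in\alpha}d\alpha
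\]
are holomorphic and uniformly bounded in $U$. On $E$, integration by parts gives $|b_n|\le C\exp(-c|n|^{1/s})$.

Fix a small circle around $0$ in $U\setminus E$. The harmonic measure of $E$ in $U\setminus E$ is bounded below on this circle. By the two-constants theorem \cite[Chapter 4]{Ransford}, the same bound on $b_n$ holds there, with other constants. Cauchy's estimate then gives $|\widehat{\chi Q_k}(n)|\le C^k\exp(-c|n|^{1/s})$. Summing the Fourier series, we get
\[
|Q_k^{(j)}|\le C^{k+j}j^{sj}\quad\text{on }J',\qquad j,k\ge1 .
\]

Take $k=4l$. By Lemma~\ref{l.degree}, $Q_k^{(j)}$ has degree $l^2$ and a leading coefficient of modulus $l^{2j}$. By Bernstein's inequality and \eqref{e.Q}, it is bounded by $C^kl^{2j}$ on the whole circle. Jensen's formula yields
\[
\log l^{2j}\le\frac1{2\pi}\int_0^{2\pi}\log|Q_k^{(j)}|\,d\alpha\le\log l^{2j}+k\log C+\frac{|J'|}{2\pi}\,j\log\frac{Cj^s}{l^2}.
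\]
With $j=\lfloor(l^2/eC)^{1/s}\rfloor$, this says that $j\le C'l$. For large $l$ this is false, because $s<2$.
\end{proof}

\section{Proof of the FK representation}\label{s.FK}

Let $G$ be any finite multigraph with parameters $u_e\in[0,1]$. Call $e$ {\bf undecided} if $0<u_e<1$. Let $G/e$ and $G\setminus e$ be obtained by setting $u_e=0$ and $u_e=1$ respectively. Let $\phi_G$ be the usual FK measure, with cluster weight $2$ and edge weights $1-u_e$ (see \cite{Grimmett}). For $x\ne y$, put
\[
\rho_G(x,y):=\frac{[\I_x^+\I_y^-]_{W_G}}{[\I_x^+\I_y^+]_{W_G}}=\frac{1-\langle\sigma_x\sigma_y\rangle_G}{1+\langle\sigma_x\sigma_y\rangle_G},
\]
where $\langle\cdot\rangle_G$ is the zero-field Ising expectation. Let $G+xy$ be $G$ with an extra edge $xy$ of parameter $0$. The Edwards--Sokal coupling gives
\begin{align}
\rho_G(x,y)&=\phi_{G+xy}[x\text{ and }y\text{ are not joined by open edges of }G],\label{e.rho}\\
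\phi_G[e\text{ is open}]&=\frac{1-u_e}{1+u_e\,\rho_{G\setminus e}(x,y)}\qquad\text{for }e=xy.\label{e.pe}
\end{align}

We prove the next three statements together.

\begin{proposition}\label{p.compare}
If $T$ is stable and $w=W_GT$, then $|[\I_x^+\I_y^-]_w|\le\rho_G(x,y)\,|[\I_x^+\I_y^+]_w|$.
\end{proposition}

\begin{lemma}\label{l.anti}
If $s$ is real and $|s|\,\rho_G(x,y)<1$, then $W_GE_s^{xy}$ is stable.
\end{lemma}

\begin{proposition}\label{p.split}
Let $T$ be strictly stable, let $e=xy$ be undecided, and put $p=\phi_G[e\text{ is open}]$. There are stable functions $U_1,U_0$ of $(\sigma_x,\sigma_y)$ such that
\[
E^e_{u_e}=E_0^e\,U_1+U_0,\qquad
[1]_{W_{G/e}U_1T}=p\,[1]_{W_GT},\qquad
[1]_{W_{G\setminus e}U_0T}=(1-p)\,[1]_{W_GT}.
\]
\end{proposition}

Before proving them, we draw the two consequences that we need. An {\bf exploration} of $G$ reveals undecided edges one at a time as open or closed. The choice of the next edge, and the decision to stop, may depend on the states already revealed. For an outcome $\omega$, let $\phi_G(\omega)$ be its probability. Let $G^\omega$ be obtained by setting $u_e=0$ on the revealed open edges and $u_e=1$ on the revealed closed ones. Conditioning $\phi_G$ on the state of $e$ gives $\phi_{G/e}$ or $\phi_{G\setminus e}$, so Proposition~\ref{p.split} can be iterated.

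\begin{corollary}[FK representation]\label{c.FK}
Let $T$ be strictly stable, and fix an exploration of $G$. There are stable functions $U_\omega$, each depending only on the spins at the endpoints of the edges revealed in $\omega$, such that
\[
W_G=\sum_\omega W_{G^\omega}U_\omega\qquad\text{and}\qquad[1]_{W_{G^\omega}U_\omega T}=\phi_G(\omega)\,[1]_{W_GT}.
\]
\end{corollary}

The functions $U_\omega$ depend on $T$ in a complicated way, but the law of $\omega$ does not depend on $T$ at all.

\begin{proof}[Proof of Theorem \ref{th.motion}(i)]
Let $\re h>0$. Take for $G$ the torus together with a ghost vertex $\mathbf g$, joined to every site by an edge of parameter $e^{-2\re h}$. Take $T=\exp(i\im h\sum_{x\in\T}\sigma_x)$. The magnetization on the torus equals $(1-\lambda)/(1+\lambda)$, where $\lambda=[\I_{\mathbf g}^+\I_0^-]_w/[\I_{\mathbf g}^+\I_0^+]_w$. By Proposition~\ref{p.compare}, $|\lambda|$ is at most its value at the real field $\re h$. Letting $L\to\infty$, we obtain for every $\beta>0$
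\begin{equation}\label{e.harnack}
m(\beta,\re h)\le\re m(\beta,h)\le\frac1{m(\beta,\re h)} .
\end{equation}
For $\beta>\beta_c$, the Poisson integral of $\nu_\beta$ therefore takes its values in $[m^*,1/m^*]$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.compare}, Lemma \ref{l.anti} and Proposition \ref{p.split}]
We use induction on the number $n$ of undecided edges. Suppose $n=0$. If $x$ and $y$ are joined by edges of parameter $0$, both sides of Proposition~\ref{p.compare} vanish. Otherwise $\rho_G(x,y)=1$, and the proposition follows from Corollary~\ref{c.LY}(b).

\medskip\noindent
{\em Proposition \ref{p.compare} for $n$ implies Lemma \ref{l.anti} for $n$.}
Delete the edges of parameter $1$. Components containing neither $x$ nor $y$ contribute stable factors, so we may assume that there are none. Let $\mathbf z'$ be the variables other than $z_x,z_y$. The polynomial of $W_GE_s^{xy}$ is
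\[
P=P_{++}(\mathbf z')+sP_{+-}(\mathbf z')z_y+sP_{-+}(\mathbf z')z_x+P_{--}(\mathbf z')z_xz_y .
\]
By Corollary~\ref{c.LY}(c), $P_{++}$ has no zero in the closed polydisc.

Suppose first that all coordinates of $\mathbf z'$ have modulus one, and let $\zeta$ be their product. Spin flip gives $P_{--}=\zeta\overline{P_{++}}$ and $P_{-+}=\zeta\overline{P_{+-}}$. Proposition~\ref{p.compare} gives $\lambda:=|sP_{+-}/P_{++}|<1$. After rotating $z_x$ and $z_y$, we have $P/P_{++}=1+\lambda z_x+\lambda z_y+z_xz_y$. This does not vanish for $|z_x|,|z_y|<1$.

Now fix such $z_x,z_y$, and put $P_\tau(\mathbf z')=P(\tau z_x,\tau z_y,\mathbf z')$ for $\tau\in[0,1]$. By compactness there is $\delta>0$ such that $|P_\tau|\ge\delta$ for all $\tau$ whenever all coordinates have modulus one. The set of $\tau$ for which $P_\tau$ has no zero in the closed polydisc is open and contains $0$. For $\tau$ in this set, the maximum principle applied to $1/P_\tau$ gives $|P_\tau|\ge\delta$ on the whole polydisc. The set is therefore also closed, and it contains $1$.

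\medskip\noindent
{\em Lemma \ref{l.anti} for $n$ implies Proposition \ref{p.split} for $n+1$.}
Put $w=W_{G\setminus e}T$ and $\rho=\rho_{G\setminus e}(x,y)$. For $\xi\in\C$, let $C_\xi=\xi\I_x^+\I_y^++\bar\xi\I_x^-\I_y^-$. Since $wE_0^e$ is strictly stable, we have $|[\I_x^-\I_y^-]_w|<|[\I_x^+\I_y^+]_w|$. The real-linear map $\xi\mapsto[C_\xi]_w$ is thus a bijection of $\C$. Choose $\xi$ such that
\begin{equation}\label{e.xi}
[C_\xi-pE^e_{u_e}]_w=0 .
\end{equation}
Then $\xi\neq0$, because $p\,[1]_{W_GT}\ne0$.

We claim that $|\xi-p|\le pu_e\rho$. If not, put $s=-pu_e/|\xi-p|$ and $\gamma=\arg(\xi-p)$. Then $|s|\rho<1$ and
\[
C_\xi-pE^e_{u_e}=|\xi-p|\,e^{i\gamma(\sigma_x+\sigma_y)/2}E_s^e .
\]
By Lemma~\ref{l.anti} for $G\setminus e$, the product of this function with $w$ is strictly stable. This contradicts \eqref{e.xi}.

The claim and \eqref{e.pe} give
\[
|1-\xi|\ge1-p(1+u_e\rho)=u_e .
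\]
Hence $U_0:=E^e_{u_e}-C_\xi$ is stable: it is the product of a positive constant, two phases and $E^e_{u_e/|1-\xi|}$. The function $U_1:=C_\xi=E_0^eC_\xi$ is stable too, and \eqref{e.xi} gives the two required identities.

\medskip\noindent
{\em Proposition \ref{p.split} for $n+1$ and Proposition \ref{p.compare} for $n$ imply Proposition \ref{p.compare} for $n+1$.}
After multiplying $T$ by $\tau^{\#\{v:\sigma_v=-1\}}$ and letting $\tau\uparrow1$ at the end, we may assume that $T$ is strictly stable. Pick an undecided edge $e$, and apply Proposition~\ref{p.split} to $G+xy$ and $T\I_x^+$. We obtain $w=w_1+w_0$, with $w_1=W_{G/e}U_1T$ and $w_0=W_{G\setminus e}U_0T$. The total $[\I_x^+\I_y^+]_w$ is shared between $w_1$ and $w_0$ in the proportions $p$ and $1-p$, where $p=\phi_{G+xy}[e\text{ is open}]$. The induction hypothesis gives
\[
|[\I_x^+\I_y^-]_w|\le\big(p\,\rho_{G/e}(x,y)+(1-p)\,\rho_{G\setminus e}(x,y)\big)\,|[\I_x^+\I_y^+]_w| .
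\]
By \eqref{e.rho}, the factor in parentheses equals $\rho_G(x,y)$.
\end{proof}

\section{Proof of the two-phase estimate}\label{s.two}

From now on we fix $u_1=e^{-2\beta_1}\in(0,u_c)$, and we let $u\in(0,u_1)$ and $\theta\in\R$. Unless stated otherwise, constants depend only on $u_1$. For a finite set $X$ of vertices of $\Z^2$ or of a torus, define
\[
w_X(\sigma):=\prod_{e\subset X}E^e_u\ \prod_{v\in X}e^{i\theta\sigma_v/2}.
\]
Let $\p X$ be the set of vertices of $X$ that have a neighbor outside $X$, and let $\Lambda_\ell=[-\ell,\ell]^2\cap\Z^2$.

We need three facts about the real model at inverse temperature $\beta_1$. They are standard consequences of the FKG inequality, planar duality, and exponential decay of connections in the subcritical phase with wired boundary conditions \cite{BDC,DRT,Grimmett}.
\begin{itemize}
\item[(F1)] In any domain containing $\Lambda_{2\ell}$, with any boundary condition, $\Lambda_{2\ell}\setminus\Lambda_\ell$ contains an open circuit around $\Lambda_\ell$ with probability at least $1-Ce^{-c\ell}$. With wired boundary conditions, the same bound holds for the event that $\Lambda_\ell$ is connected to the boundary.
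\item[(F2)] For any two domains containing $\Lambda_{4\ell}$, with any boundary conditions, the laws of the configuration in $\Lambda_{2\ell}$ differ by at most $Ce^{-c\ell}$ in total variation.
\item[(F3)] There is $\rho_*<1$ such that $\rho_G(x,y)\le\rho_*$ in both of the following cases: $G$ is a square, or a union of two congruent squares with a common side, with free boundary conditions; or $G$ is the region bounded by a wired circuit that contains $x$ or $y$.
\end{itemize}

We measure the size of a function by its largest possible effect in a Lee--Yang environment, somewhat as in the theory of complex cones \cite{Rugh}. Give each finite connected set $X$ an arbitrary base point $x\in X$. For a function $F$ of the spins in $X$, put
\begin{equation}\label{e.norm}
\|F\|_X:=\max_w\frac{|[F]_w|}{|[\I_x^+]_w|},
\end{equation}
where $w$ runs over the products of $w_X$ with fields $\I_v^++\zeta_v\I_v^-$, for $v\in\p X$ and $|\zeta_v|\le1$. The denominator does not vanish, by Corollary~\ref{c.LY}(c). So \eqref{e.norm} is a seminorm, and the maximum is attained with all $|\zeta_v|=1$. There spin flip shows that
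\begin{equation}\label{e.star}
\|F^*\|_X=\|F\|_X,\qquad\text{where }F^*(\sigma):=\overline{F(-\sigma)} .
\end{equation}

\begin{lemma}\label{l.product}
Let $X_1,\dots,X_k$ be disjoint connected sets with base points $x_i$, and let $F_i$ be a function of the spins in $X_i$.
\begin{itemize}
\item[(a)] Let $w=S\prod_iw_{X_i}$, where $S$ is stable and does not depend on the spins in the sets $X_i\setminus\p X_i$. Then
\[
\Big|\Big[\prod_iF_i\Big]_w\Big|\le\Big|\Big[\prod_i\I^+_{x_i}\Big]_w\Big|\ \prod_i\|F_i\|_{X_i}.
\]
\item[(b)] Let $Y\supset\bigcup X_i$ be a connected union of $n$ squares of a regular square tiling, of any mesh. Then
\[
\Big\|\prod_iF_i\Big\|_Y\le C_0^{\,n+k}\prod_i\|F_i\|_{X_i}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) By continuity we may assume that $S$ is strictly stable in the variables outside $\bigcup(X_i\setminus\p X_i)$. Let $b_i>\|F_i\|_{X_i}$ and $|s|\le1$. Sum $(\I^+_{x_i}+sF_i/b_i)w_{X_i}$ over the spins in $X_i\setminus\p X_i$. By \eqref{e.norm}, the result is a stable function of the spins in $\p X_i$. By Corollary~\ref{c.LY}(a), the polynomial $s\mapsto[\prod_i(\I^+_{x_i}+sF_i/b_i)]_w$ has no zero in the unit disc. Its coefficient of $s^k$ is therefore bounded in modulus by its constant term.

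(b) Let $w$ be a weight in the definition of $\|\cdot\|_Y$, and let $y$ be the base point of $Y$. Choose one vertex in each square, including $y$, and let $P$ be the set of these vertices. By Corollary~\ref{c.LY}(b), adding the pins of $P$ gives
\[
|[\textstyle\prod_i\I_{x_i}^+]_w|\le2^n\,|[\I_P^+\prod_i\I_{x_i}^+]_w| .
\]
Next, start from the single pin $y$. Add the other pins of $P$, each in a square adjacent to one already pinned, and then add the $x_i$. By Proposition~\ref{p.compare} and (F3), each new pin multiplies the modulus by at most $(1-\rho_*)^{-1}$. Together with (a), this proves (b).
\end{proof}

For a circuit $\Gamma$ of $\Z^2$, let $\langle\cdot\rangle^\pm_\Gamma$ be the normalized complex expectation for the weight $w_V\I_\Gamma^\pm$, where $V$ consists of the vertices on or inside $\Gamma$. The normalization is nonzero by Corollary~\ref{c.LY}(c) and spin flip, and $\langle F\rangle^-_\Gamma=\overline{\langle F^*\rangle_\Gamma^+}$.

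\begin{proposition}\label{p.two}
Let $F$ be a function of the spins in a connected set $X\subset\Lambda_\ell$.
\begin{itemize}
\item[(a)] There are numbers $F_\pm$, with $|F_\pm|\le C\|F\|_X$, such that for every circuit $\Gamma$ around $\Lambda_{4\ell}$,
\[
|\langle F\rangle_\Gamma^\pm-F_\pm|\le Ce^{-c\ell}\|F\|_X .
\]
\item[(b)] For every square $Y\supset\Lambda_{8\ell}$,
\[
\|F\|_Y\le C\big(|F_+|+|F_-|\big)+Ce^{-c\ell}\|F\|_X .
\]
\end{itemize}
\end{proposition}

The functionals $F\mapsto F_\pm$ are the limits of $\langle\cdot\rangle^\pm_\Gamma$ as $\Gamma$ grows, so they are linear and translation invariant. They are the two phases. Part (b) says that a function which vanishes in both of them is almost invisible from far away, whatever the environment. For $m_\pm:=(\sigma_0)_\pm$, Proposition~\ref{p.compare} and (F3) give
\begin{equation}\label{e.mpm}
m_-=-\overline{m_+},\qquad \re m_+\ge c,\qquad|m_+|\le C .
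\end{equation}

\begin{proof}
In both parts we write the relevant weight as $w=W_GT$, where $G$ has the parameter $u_1$ on its undecided edges. The factor $T$ contains the remaining couplings $E^e_{u/u_1}$, the phases and the boundary condition. Let $x$ be the base point of $X$. Since $u/u_1<1$, the function $T\I_x^+$ is strictly stable. Apply Corollary~\ref{c.FK} to it, with an exploration that reveals no edge touching $\Lambda_\ell$. Writing $w_\omega=W_{G^\omega}U_\omega T$, we get
\begin{equation}\label{e.mix}
\frac{[F]_w}{[\I_x^+]_w}=\sum_\omega\phi_G(\omega)\frac{[F]_{w_\omega}}{[\I_x^+]_{w_\omega}},\qquad\Big|\frac{[F]_{w_\omega}}{[\I_x^+]_{w_\omega}}\Big|\le\|F\|_X ,
\end{equation}
where the inequality is Lemma~\ref{l.product}(a).

Recall that the outermost open circuit $\gamma$ of an annulus can be found by revealing only edges on or outside $\gamma$. For such an outcome, $w_\omega$ forces the spins of $\gamma$ to be equal. Moreover, $U_\omega$ does not involve the spins strictly inside $\gamma$. Given the spin of $\gamma$, the weight inside it is therefore exactly the original one.

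\medskip
(a) For a circuit $\gamma$ around $X$, put $R_\gamma(F)=\langle F\rangle^+_\gamma/\langle\I_x^+\rangle^+_\gamma$. By Lemma~\ref{l.product}(a), $|R_\gamma(F)|\le\|F\|_X$. Let $G$ be the region bounded by $\Gamma$, with $\Gamma$ wired, and let $w$ be the weight that defines $\langle\cdot\rangle_\Gamma^+$. Explore the outermost open circuit $\gamma$ of $\Lambda_{2\ell}\setminus\Lambda_\ell$ around $\Lambda_\ell$. If it exists, go on to reveal all edges outside it.

By (F1), with probability at least $1-Ce^{-c\ell}$, the circuit $\gamma$ exists and is connected to $\Gamma$. Its spins are then $+1$, and the ratio in \eqref{e.mix} equals $R_\gamma(F)$. Hence
\[
\big|R_\Gamma(F)-\phi_G\big[R_\gamma(F)\,;\,\gamma\text{ exists}\big]\big|\le Ce^{-c\ell}\|F\|_X .
\]
The quantity averaged here is a function of the FK configuration in $\Lambda_{2\ell}$, and this function does not depend on $\Gamma$. By (F2), any two circuits $\Gamma,\Gamma'$ around $\Lambda_{4\ell}$ satisfy $|R_\Gamma(F)-R_{\Gamma'}(F)|\le Ce^{-c\ell}\|F\|_X$.

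This also applies to the constant function $1$, for which $\|1\|_X\le2$. By Proposition~\ref{p.compare} and (F3), $|R_\Gamma(1)-1|\le\rho_*$. Since $\langle F\rangle_\Gamma^+=R_\Gamma(F)/R_\Gamma(1)$ and $\ell$ may be increased at will, the claim for $F_+$ follows. The claim for $F_-$ follows from \eqref{e.star}.

\medskip
(b) Let $w$ be a weight in the definition of $\|\cdot\|_Y$, and let $G$ be the square $Y$ with free boundary conditions. Explore the outermost open circuit $\gamma$ of $\Lambda_{8\ell}\setminus\Lambda_{4\ell}$ around $\Lambda_{4\ell}$. When it exists,
\[
[F]_{w_\omega}=[\I_\gamma^+]_{w_\omega}\langle F\rangle_\gamma^++[\I_\gamma^-]_{w_\omega}\langle F\rangle_\gamma^- .
\]
By Corollary~\ref{c.LY}(b), followed by Proposition~\ref{p.compare} and (F3),
\[
|[\I_\gamma^-]_{w_\omega}|\le|[\I_\gamma^+]_{w_\omega}|\le2\,|[\I_\gamma^+\I_x^+]_{w_\omega}|\le\frac2{1-\rho_*}\,|[\I_x^+]_{w_\omega}| .
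\]
With (a), the ratio in \eqref{e.mix} is thus at most $C(|F_+|+|F_-|)+Ce^{-c\ell}\|F\|_X$. By (F1), the outcomes with no circuit contribute at most $Ce^{-c\ell}\|F\|_X$. Finally, replacing $x$ by the base point of $Y$ costs a factor $2/(1-\rho_*)$, by the same two inequalities.
\end{proof}

\begin{remark}\label{r.planar}
Planarity enters in an essential way at one point. Each revealed edge leaves behind phases that depend on the distant environment, and an open circuit screens all of them exactly. In higher dimensions there are no open surfaces near $\beta_c$, and we have no substitute for this step. Section~\ref{s.FK} holds on every graph.
\end{remark}

\section{Proof of the analytic motion}\label{s.motion}

We now prove Theorem~\ref{th.motion}(ii). Let $R\ge33^2$ be an integer to be chosen later, and let $\T$ be the torus of side $R^{n+2}$. We change $u$ into $u+t$, with $t$ complex, and we try to compensate for this change by a constant $\mu$ and a field $\eta$. Let $d_v(\sigma)$ be the number of disagreeing edges among $\{v,v+e_1\}$ and $\{v,v+e_2\}$, and put
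\[
g_v:=e^{\mu+\eta\sigma_v}(1+t/u)^{d_v}-1,\qquad\Xi:=\prod_{v\in\T}(1+g_v).
\]
Then
\begin{equation}\label{e.Xi}
[\Xi]_{w_\T}=e^{\mu|\T|}\,Z_\T(u+t,\,i\theta/2+\eta).
\end{equation}

For $0\le j\le n$, tile $\T$ by {\bf $j$-blocks}, which are squares of side $R^j$. A {\bf $j$-polymer} $X$ is a nonempty set of $j$-blocks that is connected through common sides. We write $|X|$ for its number of blocks. At most $16^k$ polymers of size $k$ contain a given block. We call $X$ {\bf small} if $|X|\le R$, and {\bf large} otherwise. A small polymer lifts to $\Z^2$, and its {\bf anchor} is its lexicographically first block there.

We shall define functions $K_j(X)$ of the spins in $X$, covariant under translations by $j$-blocks, such that
\begin{equation}\label{e.gas}
\Xi=\sum_{\mathcal U}\ \prod_{X\text{ component of }\mathcal U}K_j(X),
\end{equation}
where $\mathcal U$ runs over all sets of $j$-blocks. For $j=0$, let $K_0(X)$ be the sum of $\prod_{v\in S}g_v$ over the sets $S$ with $\bigcup_{v\in S}\{v,v+e_1,v+e_2\}=X$.

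To pass from $j$ to $j+1$, we assign a $(j+1)$-polymer $\bar X\supset X$ to each $j$-polymer $X$. If $X$ is large, $\bar X$ is the set of $(j+1)$-blocks that meet $X$. If $X$ is small and its anchor lies in the $(j+1)$-block $B$, then $\bar X$ is the square $B^\square$ of $33\times33$ blocks centered at $B$. Set
\[
K_{j+1}(Y):=\sum\ \prod_{i=1}^kK_j(X_i),
\]
where the sum is over the families $\{X_1,\dots,X_k\}$ of disjoint, non-adjacent $j$-polymers with $\bigcup\bar X_i=Y$. This only regroups terms, so \eqref{e.gas} is preserved.

With $C_0\ge1$ from Lemma~\ref{l.product}, let $A=\max(2^{10},eC_0)$, and define
\[
\|K_j\|:=\max_XA^{|X|}\|K_j(X)\|_X,\qquad\Pi(K_j):=\sum_X\big(K_j(X)_+,\,K_j(X)_-\big)\in\C^2 .
\]
The last sum is over the small polymers with a given anchor, and it does not depend on that anchor. We use the maximum norm on $\C^2$. By Proposition~\ref{p.two}(a), $|\Pi(K_j)|\le C\|K_j\|$. The constants in the next two lemmas do not depend on $u,\theta,j,n$, and they depend on $R$ only where indicated.

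\begin{lemma}\label{l.initial}
If $\eps:=|t|+|\mu|+|\eta|$ is small enough, then $\|K_0\|\le C\eps$ and
\[
\Pi(K_0)=(\mu+\eta m_+,\ \mu+\eta m_-)+O(|t|+\eps^2).
\]
\end{lemma}

\begin{lemma}\label{l.step}
There are $C_1$, and $\delta_R,\eps_R>0$ with $\delta_R\to0$ as $R\to\infty$, such that if $j<n$ and $\|K_j\|\le\eps_R$, then
\[
\|K_{j+1}\|\le C_1R^2|\Pi(K_j)|+\delta_R\|K_j\|,\qquad|\Pi(K_{j+1})-R^2\,\Pi(K_j)|\le\delta_R\|K_j\| .
\]
\end{lemma}

Let us first see how the theorem follows. We use the Earle--Hamilton theorem \cite{EH}: a holomorphic map of a ball of $\C^2$ into the concentric ball of half the radius has a unique fixed point, which depends holomorphically on any holomorphic parameters.

\medskip\noindent
{\em Tuning $\mu$ and $\eta$.}
Choose in this order a small $\kappa>0$, an integer $R$ with $\delta_R\le\kappa/4$, a small $\eps_0\le\eps_R$, and a small $r>0$. Put $\eps_j=2^{-j}\eps_0$. We claim that for each $j\le n$ there is a holomorphic map $\psi_j$ on $\{|t|<r\}\times\{q\in\C^2:|q|<\kappa\eps_j\}$, with $|\psi_j|\le1$, such that
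\[
(\mu,\eta)=\psi_j(t,q)\quad\text{implies}\quad\Pi(K_j)=q\ \text{ and }\ \|K_j\|\le\eps_j .
\]

Consider $j=0$. By \eqref{e.mpm}, the linear map in Lemma~\ref{l.initial} has a bounded inverse. So $\Pi(K_0)=q$ is a fixed point equation for $(\mu,\eta)$ in a ball of radius $C\kappa\eps_0$. If $\eps_0$ is small and $r\le\kappa\eps_0$, then $C$ can be chosen, independently of $\kappa$ and $R$, so that the Earle--Hamilton theorem applies. The solution satisfies $\|K_0\|\le C'\kappa\eps_0\le\eps_0$.

Assume the claim for some $j<n$. By Lemma~\ref{l.step}, for $(\mu,\eta)=\psi_j(t,q)$ we have $\Pi(K_{j+1})=R^2q+b(t,q)$, where $b$ is holomorphic and $|b|\le\kappa\eps_j/4$. For $|q'|<\kappa\eps_{j+1}$, the map $q\mapsto R^{-2}(q'-b(t,q))$ sends the ball of radius $\kappa\eps_j$ into the ball of radius $R^{-2}\kappa\eps_j$. Let $q(t,q')$ be its fixed point, and set $\psi_{j+1}(t,q')=\psi_j(t,q(t,q'))$. Then $\Pi(K_{j+1})=q'$, and
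\[
\|K_{j+1}\|\le(C_1\kappa+\kappa/4)\,\eps_j\le\eps_{j+1}
\]
if $\kappa$ is small. This proves the claim.

Let $(\mu_n(t),\eta_n(t))=\psi_n(t,0)$. By uniqueness of the fixed points, $\eta_n(0)=0$. The map $F\mapsto F^*$ replaces $(t,\mu,\eta)$ by $(\bar t,\bar\mu,-\bar\eta)$, and $(F^*)_\pm=\overline{F_\mp}$. Uniqueness therefore also shows that $\eta_n(t)$ is purely imaginary for real $t$.

\medskip\noindent
{\em Following the zeros.}
The torus has $R^4$ blocks of scale $n$. Take $0$ as its base point. For the tuned parameters, \eqref{e.gas} and Lemma~\ref{l.product}(b) give
\begin{equation}\label{e.final}
|[\Xi]_{w_\T}-[1]_{w_\T}|\le C_R\,2^{-n}\,|[\I_0^+]_{w_\T}| .
\end{equation}

Fix $\alpha\in\R$. By Theorem~\ref{th.motion}(i), the zeros of the real function $\vartheta\mapsto Z_\T(u,i\vartheta/2)$ become dense as $n\to\infty$. By Rolle's theorem, this function has critical points $\theta_n\to\Theta(u,\alpha)$. Carry out the construction above with $\theta=\theta_n$. By translation invariance, $[\sigma_0]_{w_\T}=0$ at a critical point, so $[1]_{w_\T}=2[\I_0^+]_{w_\T}\neq0$. For large $n$, \eqref{e.Xi} and \eqref{e.final} then show that
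\[
Z_\T\big(u+t,\ i\theta_n/2+\eta_n(t)\big)\neq0\qquad\text{for all }|t|<r .
\]

Now let $t$ be real, with $|t|<r$ and $u+t\in(0,u_c)$. The zeros of $\vartheta\mapsto Z_\T(u+t,i\vartheta/2)$ are real and depend continuously on $t$. They never meet $0$, nor the real number $\theta_n-2i\eta_n(t)$. The signed number of zeros between these two points is therefore independent of $t$. By Montel's theorem, $\eta_n$ converges along a subsequence to a holomorphic function $\eta$, with $|\eta|\le1$ on $|t|<r$. Since $N_{u+t}$ is continuous, we obtain
\[
N_{u+t}\big(\Theta(u,\alpha)-2i\eta(t)\big)=\alpha,\qquad\text{that is,}\qquad\Theta(u+t,\alpha)=\Theta(u,\alpha)-2i\eta(t).
\]

So $\Theta(\cdot,\alpha)$ extends holomorphically to the disc of radius $r$ around each $u\in(0,u_1)$, where $r$ does not depend on $u$ or $\alpha$. These extensions agree on overlaps, and the discs cover the $r$-neighborhood of $[0,u_1]$. There $|\Theta-\alpha|\le2\pi+2$. This completes the proof of Theorem~\ref{th.motion}. \qed

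\medskip
The two lemmas remain to be proved.

\begin{proof}[Proof of Lemma \ref{l.initial}]
We have
\[
u^{d_v}g_v=e^{\mu+\eta\sigma_v}(u+t)^{d_v}-u^{d_v}=u^{d_v}(\mu+\eta\sigma_v)+O(|t|+\eps^2),
\]
uniformly in $u\in(0,u_1)$. By Corollary~\ref{c.LY}(c), the denominator in \eqref{e.norm} is at least $(1-u_1)^{|X|}$. Hence $\|\prod_{v\in S}g_v\|_X\le C^{|X|}(C\eps)^{|S|}$ for each set $S$ in the definition of $K_0(X)$. There are at most $2^{|X|}$ such sets, and each has $|S|\ge|X|/3$. For small $\eps$ it follows that
\[
A^{|X|}\|K_0(X)\|_X\le(C\eps)^{\lceil|X|/3\rceil}.
\]
This bounds $\|K_0\|$, and it shows that the polymers with $|X|>3$ contribute $O(\eps^2)$ to $\Pi(K_0)$. The only other contribution is that of a single $g_v$. By the first display, $g_v$ differs from $\mu+\eta\sigma_v$ by $O(|t|+\eps^2)$ in seminorm.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.step}]
Write $K_{j+1}=K^{(1)}+K^{(2)}$, where $K^{(1)}$ collects the families that consist of a single small polymer.

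The function $K^{(1)}$ is supported on the squares $B^\square$, which are small since $R\ge33^2$. Its value $F=K^{(1)}(B^\square)$ is the sum of $K_j(X)$ over the small $X$ anchored in $B$. Hence $(F_+,F_-)=R^2\Pi(K_j)$, and $\Pi(K^{(1)})=R^2\Pi(K_j)$.

All these $X$ lie in the square $B'$ of $3\times3$ blocks centered at $B$. Lemma~\ref{l.product}(b) gives $\|F\|_{B'}\le C_0^{10}R^2\|K_j\|$. Apply Proposition~\ref{p.two}(b), centered at a vertex of $B$, with $\ell=2R^{j+1}$ and $Y=B^\square$. We get
\begin{equation}\label{e.K1}
\|K^{(1)}\|\le C_1R^2|\Pi(K_j)|+CR^2e^{-cR}\|K_j\| .
\end{equation}

For $K^{(2)}$, put $\lambda(X)=C_0(eC_0A)^{|\bar X|}A^{-|X|}$. Since $|Y|\le\sum|\bar X_i|$, Lemma~\ref{l.product}(b) shows that a family $\{X_i\}$ contributes at most $e^{-|Y|}\prod_i(\lambda(X_i)\|K_j\|)$ to $A^{|Y|}\|K^{(2)}(Y)\|_Y$.

A large polymer $X$ is covered by a walk through at most $2|X|$ blocks. Cut this walk into at most $3|X|/R$ pieces of at most $R$ blocks. Each piece meets at most four $(j+1)$-blocks, so $|\bar X|\le12|X|/R$. By the choice of $A$ and $R$, we then have $\lambda(X)\le C_0A^{-|X|/2}\le C_032^{-|X|}$.

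The sum of $\lambda(X)$ over the large $X\subset Y$ is thus at most $C_0R^22^{-R}|Y|$. The sum over all $X\subset Y$ is at most $C_R|Y|$. If $C_R\|K_j\|\le1$, we conclude that
\begin{align*}
A^{|Y|}\|K^{(2)}(Y)\|_Y&\le e^{-|Y|}\Big(C_0R^22^{-R}|Y|\,\|K_j\|+\sum_{k\ge2}\frac{(C_R|Y|\,\|K_j\|)^k}{k!}\Big)\\
&\le C_0R^22^{-R}\|K_j\|+C_R^2\|K_j\|^2 .
\end{align*}
Choose $\eps_R$ so small that the second term is at most the first. The lemma follows from this bound, \eqref{e.K1}, and $|\Pi(K^{(2)})|\le C\|K^{(2)}\|$.
\end{proof}

\section{Without an exceptional set}\label{s.without}

If a continuation is required to be analytic in the temperature as well, then no temperature has to be excluded, not even the critical one.

\begin{theorem}
Let $\beta\ge\beta_c$ and $\theta\in\R$. No function holomorphic near the point $(\beta,i\theta/2)$ of $\C^2$ agrees with $m(\beta',h)$ for real $\beta'>\beta_c$ and $\re h>0$.
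\end{theorem}

\begin{proof}
Such a function would continue $m(\beta',\cdot)$ across $i\theta/2$ for all $\beta'$ in an interval of $(\beta_c,\infty)$. The set $\mathcal E$ contains no interval, so this contradicts Theorem~\ref{th.main}.
\end{proof}

\begin{remark}
At $\beta_c$, inequality \eqref{e.harnack} extends the lower bound of Theorem~\ref{th.CGN} to complex fields: $\re m(\beta_c,h)\ge c\,(\re h)^{1/15}$ for $0<\re h\le1$, uniformly in $\im h$. We do not prove that the critical isotherm itself has a natural boundary. That would require Proposition~\ref{p.two} at $\beta_c$ for $\theta\ne0$, and also a way to treat one prescribed temperature. The cases $\beta<\beta_c$ and dimension three (see Remark~\ref{r.planar}) are not covered either.
\end{remark}

\end{document}
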